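# Convexity of the energy and the sharp ionization threshold for large bosonic atoms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state energy of a bosonic atom with large nuclear charge $Z$ is convex in the particle number, over the whole range of particle numbers. The maximal number of bound particles is $t_cZ+O(1)$, where $t_c\approx1.21$ is the critical Hartree mass. For large $N$ the critical nuclear charge is unique and has a complete asymptotic expansion in $1/N$. The proof extends perturbation theory around the Bogoliubov Hamiltonian to the ionization threshold, where there is no spectral gap.

## 1. Introduction

For real $Z>0$, let $E(N,Z)$ be the bottom of the spectrum of
$$\sum_{i=1}^N\Big(-\Delta_i-\frac Z{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}$$
on symmetric functions in $L^2(\mathbb R^{3N})$, with $E(0,Z)=0$. Call $N$ *bound* if $E(N,Z)<E(N-1,Z)$. Let $N_c(Z)$ be the largest bound $N$.

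### Previous results

**Convexity.** The conjecture that atomic energies are convex in $N$ is Question 7 of Lieb [L83] and Problem 10A of Simon [Si], where it is posed for electrons. Even its consequence that $N-1$ is bound whenever $N$ is bound is listed as open in [N]. According to [DLN], the only nontrivial proved case was that of lithium-like atoms. Di Marino, Lewin and Nenna [DLN] showed that both statements fail, also for bosons, for a molecule with six nuclei of small charge.

**The critical charge.** Bellazzini, Frank, Lieb and Seiringer [BFLS] state as an open question whether the charges $Z$ that bind $N$ particles form a single interval.

**Maximal ionization.** For bosons, Benguria and Lieb [BL] and Solovej [So] proved $N_c(Z)=t_cZ+o(Z)$. I know of no earlier estimate with bounded remainder. Non-asymptotic upper bounds are in [L84, BG]. The bound $N_c\le Z+C$ announced for fermions in [O] is false for bosons.

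**Expansions.** Bach [Ba] found the leading order of the bosonic ionization energy. For fixed $(N-1)/Z<t_c$, Bogoliubov theory was justified in [LNSS]. In that regime the energy was expanded to all orders by Boßmann, Petrat and Seiringer [BPS], and the ionization energy in [BLMP]. These expansions use a spectral gap, which closes at $t_c$.

### New results

**Theorem 1.** There are $Z_0,c,C>0$ such that for every $Z\ge Z_0$ the function $N\mapsto E(N,Z)$ is convex on $\{0,1,2,\dots\}$. The bound numbers are exactly $1,\dots,N_c(Z)$, and
$$cZ\le E(N+1,Z)-2E(N,Z)+E(N-1,Z)\le CZ\qquad(1\le N<N_c(Z)).$$

**Theorem 2.** We have $N_c(Z)=t_cZ+O(1)$. More precisely, there are real constants $b_0,b_1,\dots$ such that for every $p\ge1$, as $Z\to\infty$,
$$N_c(Z)=\Big\lfloor t_cZ+\sum_{j=0}^{p-1}b_jZ^{-j}+O(Z^{-p})\Big\rfloor .$$

**Theorem 3.** For every sufficiently large $N$ there is a number $Z_c(N)$ such that $N$ is bound if and only if $Z>Z_c(N)$. There are real constants $a_0=-b_0/t_c,\ a_1,\dots$ such that for every $p\ge1$,
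$$Z_c(N)=\frac N{t_c}+\sum_{j=0}^{p-1}a_jN^{-j}+O(N^{-p}).$$

The coefficients are determined by the recursion (15) below. The constant $Z_0$ is not explicit, and no claim is made about fermions.

### Method

The main idea comes from [BPS]: carry out Rayleigh–Schrödinger perturbation theory around the Bogoliubov Hamiltonian in the excitation Fock space of [LNSS]. As in [BLMP], neighbouring particle numbers are expanded around the same condensate. Three ingredients replace the gap.

1. The Bogoliubov Hamiltonian can be inverted on rapidly decaying functions, because an escaping particle sees a repulsive Coulomb tail. This gives quasimodes of arbitrary accuracy (Sections 3 and 4).
2. A screening inequality shows that bound ground states decay rapidly, however weak the binding (Section 5).
3. Every such state is close to the Bogoliubov vacuum. Its energy therefore agrees with that of the quasimode (Section 6).

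## 2. Preliminaries

Put $\lambda=1/Z$, $T=-\Delta-|x|^{-1}$ and $V=\sum_{i<j}|x_i-x_j|^{-1}$. By scaling, $E(N,Z)=Z^2E_N$, where $E_N$ is the bottom of the spectrum of
$$H_N=\sum_iT_i+\lambda V.$$
Write $D(f,g)=\iint\overline{f(x)}g(y)|x-y|^{-1}dx\,dy$, $D[f]=D(f,f)$ and $\langle x\rangle=(1+|x|^2)^{1/2}$.

We use the following known results.

**(K1)** $E_N\le E_{N-1}$. If $N$ is bound, $E_N$ is an isolated simple eigenvalue (HVZ and Perron–Frobenius theorems), and $N<2Z+1$ [L84].

**(K2)** Let $\Theta\in H^1$ be normalized and symmetric, with one-body density matrix $\gamma$ of trace $N$ and density $\rho$. Then [HO, LO]
$$\operatorname{tr}(-\Delta\gamma)\ge\|\nabla\sqrt\rho\|^2,\qquad \langle\Theta,V\Theta\rangle\ge\tfrac12D[\rho]-1.68\int\rho^{4/3}.$$

**(K3)** Let $\mathcal E(v)=\langle v,Tv\rangle+\frac12D[|v|^2]$ and $e(t)=\inf\{\mathcal E(v):\|v\|^2\le t\}$. There is $t_c\in(1,2)$ such that for $0<t\le t_c$ this problem has a unique nonnegative minimizer $\sqrt t\,u_t$. It satisfies $\|u_t\|=1$, $u_t>0$ and
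$$h_tu_t=0,\qquad h_t=T+t\Phi_t+\mu_t\ge0,\qquad \Phi_t=u_t^2*|x|^{-1}.$$
Moreover $\mu_t>0$ for $t<t_c$, and $\mu_{t_c}=0$ [BBL, L81, BL].

At $t=0$, take the hydrogen ground state and $\mu_0=1/4$. We usually drop the index $t$. Put $d=D[u^2]$ and $\mathfrak h=\{u\}^\perp$, and let $q$ be the projection onto $\mathfrak h$. **All constants are uniform in $t\in[0,t_c]$.** Completing a square gives
$$\mathcal E(v)=\langle v,hv\rangle+\tfrac12D[|v|^2-tu^2]-\mu\|v\|^2-\tfrac12t^2d.\tag{1}$$

Let $\mathcal S^0$ consist of the functions $f$ on $\mathbb R^{3\ell}$ with $\langle X\rangle^mf\in L^2$ for all $m$. Let $\mathcal S^1$ consist of those with $f,\nabla f\in\mathcal S^0$. For $t$-dependent functions, membership includes uniform bounds on these norms. Continuity of linear maps is also meant uniformly in $t$.

Tensor products preserve both classes. Contracting two $\mathcal S^0$ functions over common variables gives an $\mathcal S^0$ function. By Hardy's inequality, multiplication by $|x_i-x_j|^{-1}$ maps $\mathcal S^1$ continuously to $\mathcal S^0$.

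Finally, fix $1<t_0<t_1<t_c$ and define
$$\|f\|_*^2=\|\nabla f\|^2+\|\langle x\rangle^{-1/2}f\|^2 .$$

**Lemma 1.**

(a) We have $\|u\|_{H^2}+\|\Phi\|_\infty\le C$ and $c\le d\le C$. There are $r\ge1$ and $\zeta\in C_c^\infty(\{|x|<r\})$, $0\le\zeta\le1$, such that $t\int\zeta u^2\ge(t_0+t_1)/2$ for $t\ge t_1$, and $t\Phi+\mu\ge t_0/(|x|+r)$ for all $t$.

(b) Let $h_\flat=T+t_0/(|x|+r)$ and $\omega=\min(\langle x\rangle,L)^m$. Uniformly in $L\ge1$,
$$\operatorname{Re}\langle\omega^2f,hf\rangle\ge\operatorname{Re}\langle\omega^2f,h_\flat f\rangle\ge c\|\omega f\|_*^2-C_m\|f\|_*^2\qquad(f\in H^1).\tag{2}$$
In particular $u\in\mathcal S^1$.

(c) For $f\in H^1\cap\mathfrak h$ we have $\langle f,hf\rangle\ge c\|f\|_*^2$. If $t\le t_1$, also $\langle f,hf\rangle\ge c\|f\|^2$.

*Proof.* (a) The function $u_t$ is the unique nonnegative minimizer of $\langle u,Tu\rangle+\frac t2D[u^2]$ over $\|u\|\le1$. It is therefore bounded in $H^1$. Hardy's inequality and the equation then bound $\Phi$, $\mu$ and $\|u\|_{H^2}$.

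If $t_j\to t$, every weak limit of $u_{t_j}$ is a minimizer by lower semicontinuity, so it equals $u_t$. All norms equal one, so the convergence is strong in $L^2$, and by interpolation in $H^1$. Thus $u,d,\mu$ are continuous on $[0,t_c]$.

Compactness gives $d\ge c$, the function $\zeta$, and $\mu\ge c$ on $[0,t_1]$. For $t\ge t_1$ use $\Phi(x)\ge(|x|+r)^{-1}\int\zeta u^2$. For $t\le t_1$ enlarge $r$ so that $t_0/r\le\mu$.

(b) The first inequality follows from (a). The potential $v_\flat$ of $h_\flat$ is at least $c/\langle x\rangle$ for large $|x|$, while $|\nabla\omega|^2/\omega^2\le m^2/\langle x\rangle^2$. Hence
$$\operatorname{Re}\langle\omega^2f,h_\flat f\rangle=\|\nabla(\omega f)\|^2+\int(v_\flat\omega^2-|\nabla\omega|^2)|f|^2\ge c\|\omega f\|_*^2-C_m\int_{|x|\le r_m}\frac{|f|^2}{|x|}.\tag{3}$$
Hardy's inequality gives (2). Taking $f=u$ and $L\to\infty$ gives $u\in\mathcal S^1$.

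(c) Suppose $t_j\to t$, $f_j\perp u_{t_j}$, $\|f_j\|_*=1$ and $\langle f_j,h_{t_j}f_j\rangle\to0$. Pass to a weak limit $f$ for the norm $\|\cdot\|_*$. The uniform decay of $u$ gives $\int u_tf=0$.

The ground state representation gives $\|u\nabla\psi-\psi\nabla u\|^2\le\|u\|_\infty^2\langle\psi,h\psi\rangle$ for all $\psi\in H^1$. In the limit, $u_t\nabla f=f\nabla u_t$. So $f$ is a multiple of $u_t$, and $f=0$. By Rellich's theorem and Hardy's inequality, the last integral in (3) tends to zero for $f_j$. With $m=0$ this contradicts $\|f_j\|_*=1$.

The last claim follows from $\mu\|f\|^2\le\langle f,hf\rangle+C\|f\|_*^2$. ∎

**Lemma 2.** If $v\in H^1$ is real and $\int\langle x\rangle v^2\le C'$, then
$$(\|v\|^2-t_c)^2\le C\big(\mathcal E(v)-e(t_c)\big),$$
where $C$ depends only on $C'$. Moreover $\mu_t\ge c(t_c-t)$.

*Proof.* Use (1) at $t_c$. Write $\delta^2=\mathcal E(v)-e(t_c)$ and $v=\alpha u+f$ with $f\perp u$. Then $\|f\|_*\le C\delta$, and so $\|f\|^2\le\|f\|_*\|\langle x\rangle^{1/2}f\|\le C\delta$. By Cauchy–Schwarz for $D$,
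$$\Big|(\alpha^2-t_c)d+2\alpha\int\Phi uf+\int\Phi f^2\Big|=|D(u^2,v^2-t_cu^2)|\le C\delta .$$
Hence $|\alpha^2-t_c|\le C\delta$, which proves the first claim.

Apply it to $\sqrt t\,u_t$, and apply (1) at $t$ to $\sqrt{t_c}\,u_{t_c}$. This gives $c(t_c-t)^2\le e(t)-e(t_c)\le\mu_t(t_c-t)$. ∎

## 3. Bogoliubov theory without a gap

We identify Hilbert–Schmidt operators with their kernels.

**Lemma 3.** Let $A$ and $\Gamma\ge1$ be operators on $\mathfrak h$ such that $A-h$ and $\Gamma-1$ have real kernels in $\mathcal S^0$. Suppose $\Gamma A$ is symmetric on $H^2\cap\mathfrak h$ and $\Gamma A\ge ch$. Then for $\ell\ge1$ and $\psi\in\mathcal S^0\cap\mathfrak h^{\otimes\ell}$, the equation
$$(A_1+\dots+A_\ell)f=\psi$$
has a unique solution in $H^2\cap\mathfrak h^{\otimes\ell}$. The map $\psi\mapsto f$ is continuous from $\mathcal S^0$ to $\mathcal S^1$.

*Proof.* The operator $\sum A_j$ is a bounded perturbation of $\sum h_j$. It is symmetric and nonnegative for the equivalent inner product $\langle\cdot,\Gamma^{\otimes\ell}\cdot\rangle$, and hence self-adjoint for it. So $(\sum A_j+\delta)f=\psi$ is solvable for $\delta>0$.

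Let $\|\cdot\|_{*,j}$ denote the norm $\|\cdot\|_*$ in $x_j$ and the $L^2$ norm in the other variables. Pairing the equation with $\Gamma^{\otimes\ell}f$ and using Lemma 1(c) gives
$$c\sum_j\|f\|_{*,j}^2\le\|f\|_{*,1}\|\langle x_1\rangle^{1/2}\Gamma^{\otimes\ell}\psi\|.$$
Thus $\|f\|_{*,j}\le C\|\langle x_1\rangle^{1/2}\psi\|$. With $\delta=0$ this also proves uniqueness.

Next pair with $\omega(x_1)^2\Gamma'f$, where $\Gamma'=1\otimes\Gamma^{\otimes(\ell-1)}$. Each $j\ge2$ contributes at least $c\|\omega f\|_{*,j}^2$. For $h_1$, apply (2) to $\Gamma'^{1/2}f$. The term $A_1-h_1$ is bounded by $C_m\|f\|_{*,1}^2$, because its kernel is in $\mathcal S^0$. We obtain
$$c\sum_j\|\omega(x_1)f\|_{*,j}^2\le C_m\|f\|_{*,1}^2+C\|f\|_{*,1}\|\langle x_1\rangle^{2m+1/2}\psi\|.$$
Let $L\to\infty$, and repeat with the other variables in place of $x_1$. This bounds $f$ in $\mathcal S^1$, and by the equation in $H^2$, uniformly in $\delta\le1$. Take a weak limit as $\delta\to0$. ∎

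**Lemma 4.** Let $B\ge0$ on $\mathfrak h$ have a real kernel in $\mathcal S^0$. There is an operator $k$ on $\mathfrak h$ with real kernel in $\mathcal S^1\cap H^2$ such that $0\le k\le1-c$ and
$$hk+kh=(1-k)B(1-k).\tag{4}$$

*Proof.* Lemma 3 with $A=h$, $\Gamma=1$ gives $X\in\mathcal S^1$ with $hX+Xh=B$. Let $P_j=1_{[1/j,j]}(h)$ and $B_j=P_jBP_j$. On the range of $P_j$ use the usual diagonalization formula (compare [GS]):
$$1+G_j=h^{-1/2}\big(h^{1/2}(h+2B_j)h^{1/2}\big)^{1/2}h^{-1/2}.$$
Operator monotonicity of the square root gives $G_j\ge0$. Also $(1+G_j)h(1+G_j)=h+2B_j$. Consequently
$$G_j=\int_0^\infty e^{-\tau h}(2B_j-G_jhG_j)e^{-\tau h}d\tau\le2P_jXP_j .$$
The operator $k_j=G_j/(2+G_j)$ solves (4) with $B_j$ in place of $B$. It satisfies $0\le k_j\le P_jXP_j$ and $\|k_j\|\le\|X\|/(1+\|X\|)$.

Let $k$ be a weak operator limit of a subsequence. Since $P_j\to1$ strongly on $\mathfrak h$, we have $0\le k\le X$. Thus $\|\omega k\omega\|_{HS}\le\|\omega X\omega\|_{HS}$, so $k\in\mathcal S^0$.

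Since $B$ is compact, (4) holds when tested on vectors in $\bigcup_j\operatorname{Ran}P_j$. Products of such vectors span a core for $h_1+h_2$, so $k\in H^2$. The right side of (4) is in $\mathcal S^0$, so Lemma 3 gives $k\in\mathcal S^1$. ∎

Define
$$M=(1-k)^{-1}h(1-k)^{-1},\qquad A=h+(1-k)B,\qquad\Gamma=(1-k^2)^{-1}.$$
Since $k$ maps $L^2$ into $H^2$, the operators $1\pm k$ and their inverses preserve the domain of $h$. Equation (4) gives
$$(1+k)M(1+k)=h+2B,\quad M+kMk=h+B,\quad Mk+kM=B,\quad\Gamma A=M.\tag{5}$$
By Lemma 1(c), $\|h^{1/2}kf\|\le C\|\langle x\rangle^{-1/2}f\|\le C\|h^{1/2}f\|$ on $\mathfrak h$. Hence $(1-k)h(1-k)\le Ch$, that is, $M\ge ch$. So Lemma 3 applies to $A$.

Let $\mathcal F$ be the bosonic Fock space over $\mathfrak h$, with vacuum $\Omega$ and number operator $\mathcal N$. We use the convention $\int f(x)a_x^*dx=a^*(qf)$. Put
$$\mathbb H(B)=d\Gamma(h+B)+\tfrac12\iint B(x,y)(a_x^*a_y^*+a_xa_y),\qquad b_x=a_x+a^*(k(x,\cdot)).$$
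Regard $b\chi=(x\mapsto b_x\chi)$ as an element of $\mathfrak h\otimes\mathcal F$. Expanding the square and using (5), we find for normalized $\chi$ in the form domain of $d\Gamma(h+1)$
$$\langle\chi,\mathbb H(B)\chi\rangle=E_B+Y(\chi),\qquad Y(\chi)=\|M^{1/2}b\chi\|^2,\qquad E_B=-\tfrac12\operatorname{tr}(kB).\tag{6}$$
The same identity for $2B$ gives $\mathbb H(B)-\frac12d\Gamma(h)=\frac12\mathbb H(2B)\ge-C$. Therefore
$$\langle\chi,d\Gamma(h)\chi\rangle\le2Y(\chi)+C.\tag{7}$$

Define
$$\mathcal G=\det(1-k^2)^{1/4}\exp\Big(-\tfrac12\iint k(x,y)a_x^*a_y^*\Big),\qquad\chi_0=\mathcal G\Omega .$$
Diagonalizing $k$ gives $\langle\chi_0,y^{\mathcal N}\chi_0\rangle=\det(1-k^2)^{1/2}\det(1-y^2k^2)^{-1/2}$ for $0\le y\|k\|<1$. So $\chi_0$ is a unit vector with uniformly bounded moments of $\mathcal N$.

In an eigenbasis of $k$, the operators $(1-k_i^2)^{-1/2}(a_i+k_ia_i^*)$ are unitarily equivalent to the $a_i$, with vacuum $\chi_0$. It follows that
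$$\operatorname{dist}(\chi,\mathbb C\chi_0)\le C\|b\chi\|.\tag{8}$$

From now on let $K$ be the compression to $\mathfrak h$ of the kernel $u(x)u(y)/|x-y|$. It is nonnegative and lies in $\mathcal S^0$. Set $B=tK$, $\mathbb H=\mathbb H(B)$, $g=q\Phi u$ and
$$\beta=\sup_{0\ne f\in H^1\cap\mathfrak h}\frac{|\langle g,f\rangle|^2}{\langle f,(h+2B)f\rangle},\qquad\kappa=d-2t\beta .$$
We have $|\langle g,f\rangle|^2=|D(u^2,uf)|^2\le d\langle f,Kf\rangle$. Also $K\le Ch$ by Lemma 1(c). Thus $\beta\le d/(2t+1/C)$, and
$$c\le\kappa\le d.\tag{9}$$

Put $g'=(1+k)^{-1}g$. By (5), $\beta$ is the best constant in $|\langle g',f\rangle|^2\le\beta\langle f,Mf\rangle$. Since $a(g)+a^*(g)=b(g')+b(g')^*$, we get
$$|\langle\chi,(a(g)+a^*(g))\chi\rangle|\le2\sqrt{\beta Y(\chi)}.\tag{10}$$

## 4. Quasimodes to all orders

Given $N$, $\lambda$ and a base point $t\in(0,t_c]$, put
$$n=t/\lambda,\qquad s=N-1-n,\qquad\varepsilon=n^{-1/2},\qquad\sigma=\varepsilon s,\qquad z=(\varepsilon,\sigma).$$
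The numbers $n$ and $s$ need not be integers. Define
$$L_N=-\mu N-\tfrac12td(n+1),\qquad E_N^H=L_N+\tfrac12td(\sigma^2+\varepsilon\sigma),$$
and $W(x,y)=|x-y|^{-1}-\Phi(x)-\Phi(y)+d$. Direct substitution gives
$$H_N=E_N^H+\sum_ih_i+\lambda s\sum_i(\Phi(x_i)-d)+\lambda\sum_{i<j}W(x_i,x_j).$$

Let $U$ be the unitary excitation map of [LNSS] from the $N$-boson space onto the sectors $\mathcal N\le N$ of $\mathcal F$. For $f,f'\in\mathfrak h$, it transforms $a^*(u)a(u)$ into $N-\mathcal N$ and $a^*(f)a(u)$ into $a^*(f)\sqrt{N-\mathcal N}$, and it fixes $a^*(f)a(f')$. Since $\int W(x,y)u(y)^2dy=0$, we obtain, as in [BPS, Appendix A],
$$\begin{aligned}U(H_N-E_N^H)U^*={}&d\Gamma(h)+\lambda s\,\mathbb K_0+\lambda(N-\mathcal N)\mathbb K_1+\lambda\mathbb K_4\\&+\lambda\Big[\mathbb K_2\sqrt{(N-\mathcal N)(N-\mathcal N-1)}+(\mathbb K_3+s\,a^*(g))\sqrt{N-\mathcal N}+\text{h.c.}\Big].\end{aligned}\tag{11}$$
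Here
$$\mathbb K_0=d\Gamma(q(\Phi-d)q),\qquad\mathbb K_1=d\Gamma(K),\qquad\mathbb K_2=\tfrac12\iint K(x,y)a_x^*a_y^*,$$
$$\mathbb K_3=\iint W(x,y)u(x)a_x^*a_y^*a_y,\qquad\mathbb K_4=\tfrac12\iint W(x,y)a_x^*a_y^*a_xa_y .$$
We have $W\ge-C$, and $\sup_y\int W(x,y)^2u(x)^2dx\le C$ by Hardy's inequality. So on the sector $\mathcal N=\ell$,
$$\|\mathbb K_0\|+\|\mathbb K_1\|+\|\mathbb K_2\|\le C(\ell+1),\qquad\|\mathbb K_3\|\le C(\ell+1)^{3/2},\qquad\mathbb K_4\ge-C\ell^2.\tag{12}$$

**Proposition 5.** There are real numbers $\eta_\alpha(t)=O(t)$, indexed by $\alpha\in\mathbb N_0^2\setminus\{0\}$, with the following properties. They vanish for odd $|\alpha|$, and $\eta_{02}=-t^2\beta$. For $m\ge1$ put
$$F_m=E_N^H+E_B+\sum_{1\le|\alpha|\le m}\eta_\alpha z^\alpha .$$
For $|z|\le1$ there is a symmetric $\Xi_m\in H^2(\mathbb R^{3N})$ such that, for every $p$,
$$\|(H_N-F_m)\Xi_m\|\le C_mt|z|^{m+1},\qquad\langle U\Xi_m,d\Gamma(q\langle x\rangle^pq)U\Xi_m\rangle\le C_{m,p}.\tag{13}$$
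Moreover $\|U\Xi_m-\chi_0\|\to0$ as $z\to0$, uniformly in $t$.

*Proof.* **Step 1: removing the square roots.** We use a transformation of Dyson–Maleev type [Dy]. Let
$$J(\ell)=\big(N(N-1)\cdots(N-\ell+1)/n^\ell\big)^{1/2},$$
which vanishes for $\ell>N$. We have $J(\ell)^2\le\exp((|s|+2)^2/n)\le C$. For fixed $\ell$, $J(\ell)\to1$ as $z\to0$.

The identity $\sqrt{N-\ell}\,J(\ell)=\sqrt n\,J(\ell+1)$ turns (11) into
$$(H_N-E_N^H)U^*J(\mathcal N)=U^*J(\mathcal N)\mathcal H,$$
where, with $\nu=(N-\mathcal N)/n=1+\varepsilon\sigma+\varepsilon^2(1-\mathcal N)$,
$$\mathcal H=d\Gamma(h)+t\Big\{\nu\mathbb K_1+\mathbb K_2+\nu(\nu-\varepsilon^2)\mathbb K_2^*+\varepsilon(\mathbb K_3+\nu\mathbb K_3^*)+\varepsilon^2\mathbb K_4+\sigma\big(a^*(g)+\nu a(g)\big)+\varepsilon\sigma\mathbb K_0\Big\}.$$
Thus $\mathcal H=\mathbb H+t\sum_{1\le|\alpha|\le4}z^\alpha V_\alpha$. Each $V_\alpha$ changes $\mathcal N$ by an amount of the same parity as $|\alpha|$. Also $V_{01}=a^*(g)+a(g)$ and $V_{02}=0$.

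**Step 2: conjugation by $\mathcal G$.** Let $\mathcal P^j$ be the set of vectors in $\mathcal F$ with finitely many nonzero components, all in $\mathcal S^j$. Sector by sector,
$$a_x^*\mathcal G=\mathcal Ga_x^*,\qquad a_x\mathcal G=\mathcal G\tilde a_x,\qquad\tilde a_x=a_x-a^*(k(x,\cdot)).$$
So $V_\alpha\mathcal G=\mathcal G\tilde V_\alpha$, where $\tilde V_\alpha$ arises by replacing $a$ with $\tilde a$.

For $\phi\in\mathcal P^1$, the components of $\tilde a_x\phi$ and $\tilde a_x\tilde a_y\phi$ lie in $\mathcal S^1$ as functions of all variables, including $x$ and $y$. The remaining operations in $\tilde V_\alpha$ are tensor products, contractions, projections, symmetrization, and at most one multiplication by $W$ or $\Phi-d$. Hence $\tilde V_\alpha:\mathcal P^1\to\mathcal P^0$ is continuous on each sector.

Make the same substitution in $\mathbb H$. The coefficient of $a^*a^*$ vanishes by (4), and
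$$\mathbb H\mathcal G=\mathcal G(E_B+\mathbb L),\qquad\mathbb L=d\Gamma(A)+t\mathbb K_2^*.\tag{14}$$

**Step 3: the recursion.** Given $\psi\in\mathcal P^0$, we can solve $\mathbb L\phi=\psi+\eta\Omega$ for a number $\eta$ and a vector $\phi\in\mathcal P^1$ with $H^2$ components and no vacuum component. Indeed $\mathbb K_2^*$ lowers $\mathcal N$, so Lemma 3 determines $\phi$ from the top sector downwards. The vacuum sector then determines $\eta$. Both depend linearly and continuously on $\psi$.

Set $\phi_0=\Omega$ and, for $\alpha\ne0$, solve
$$\mathbb L\phi_\alpha=\eta_\alpha\Omega+\sum_{0<\alpha'<\alpha}\eta_{\alpha'}\phi_{\alpha-\alpha'}-t\sum_{0<\alpha'\le\alpha}\tilde V_{\alpha'}\phi_{\alpha-\alpha'},\tag{15}$$
with the componentwise partial order. By induction, $\phi_\alpha$ and $\eta_\alpha$ are real and $O(t)$ for $\alpha\ne0$. Also $\phi_\alpha$ lives in sectors of the parity of $|\alpha|$, so $\eta_\alpha=0$ for odd $|\alpha|$.

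Put
$$\Xi_m=U^*J(\mathcal N)\,\mathcal G\sum_{|\alpha|\le m}z^\alpha\phi_\alpha .$$
It lies in $H^2$, because $u$, $k$ and the components of $\phi_\alpha$ do. The moment bounds for $\chi_0$ show that $\mathcal G$ is uniformly bounded on each fixed sector.

By (15), the residual is a finite sum of terms of degree at least $m+1$ in $z$, each $O(t)$. This proves the first bound in (13). The second follows from $a_x\mathcal G=\mathcal G\tilde a_x$ and the boundedness of $J$. The convergence to $\chi_0$ follows from the properties of $J$ and the moment bounds.

**Step 4: the coefficient $\eta_{02}$.** We have $\tilde V_{01}=a^*((1-k)g)+a(g)$. Let $Af=(1-k)g$, or equivalently $Mf=g'$. Then $\langle f,Mf\rangle=\beta$. The recursion gives $\phi_{01}=-ta^*(f)\Omega$ and $\phi_{02}=\frac12t^2a^*(f)^2\Omega$. Its vacuum component and (5) give
$$\eta_{02}=\tfrac12t^2\langle f,Bf\rangle-t^2\langle g,f\rangle=t^2\langle f,kMf\rangle-t^2\langle f,(1+k)Mf\rangle=-t^2\beta.\qquad∎$$

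## 5. Uniform decay of bound ground states

Fix $S\ge2$. Call the parameters *admissible* if

- $|s|\le S$, or
- $t=t_c$, $s\ge0$ and $N<2Z+1$.

In Sections 5 and 6 the parameters are admissible and $n$ is large. Constants may depend on $S$. Note that $N\asymp n$ and $\lambda N\le C$.

We first record the upper bound
$$E_N\le L_N+E_B+C/n.\tag{16}$$
For $|s|\le S$ this follows from Proposition 5. In the second case $\mu=0$, so $L_N$ does not depend on $N$. We can then use $E_N\le E_{N'}$, where $N'\le N$ has $0\le s'<1$.

Next we use the lower bound of Benguria and Lieb [BL]. Suppose $\Theta$ is normalized and $\langle\Theta,H_N\Theta\rangle\le N$. Since $T\ge-\Delta/2-C$, we have $\operatorname{tr}(-\Delta\gamma)\le CN$. Hölder's and Sobolev's inequalities give $\int\rho^{4/3}\le CN^{5/6}\|\nabla\sqrt\rho\|\le CN^{4/3}$. So (K2) yields
$$\langle\Theta,H_N\Theta\rangle\ge L_N+\operatorname{tr}(h\gamma)+\tfrac1{2\lambda}D[\lambda\rho-tu^2]-Cn^{1/3},\tag{17}$$
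$$\langle\Theta,H_N\Theta\rangle\ge\lambda^{-1}\mathcal E(\sqrt{\lambda\rho})-Cn^{1/3}.\tag{18}$$

**Lemma 6.** Suppose $t\ge t_1$ and $N$ is bound, with ground state $\Psi$. Then $\int\langle x\rangle^m\rho_\Psi\le C_mN$ for every $m$, and $|s|\le Cn^{2/3}$.

*Proof.* We claim that, as forms on the $(N-1)$-boson space,
$$\lambda\sum_{j=1}^{N-1}\zeta(x_j)\ge t_0-(H_{N-1}-E_{N-1}).\tag{19}$$
Take a normalized state. If its energy exceeds $E_{N-1}$ by at least $t_0$, the inequality is trivial. Otherwise (16) and (17), applied to $N-1$ with $S+1$ in place of $S$, give $D[\lambda\rho-tu^2]\le Cn^{-2/3}$. Then
$$\Big|\int\zeta(\lambda\rho-tu^2)\Big|\le C\|\nabla\zeta\|\,D[\lambda\rho-tu^2]^{1/2}=o(1),$$
and Lemma 1(a) gives $\lambda\int\zeta\rho\ge t_0$. This proves (19).

We have $|x-y|^{-1}\ge\zeta(y)/(|x|+r)$, $r\ge1$ and $H_{N-1}-E_{N-1}\ge0$. So (19) gives, for **every** $x\in\mathbb R^3$, the screening inequality
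$$H_{N-1}-E_{N-1}+\lambda\sum_{j=1}^{N-1}\frac1{|x-x_j|}\ge\frac{t_0}{|x|+r}.$$

As in [L84], pair the eigenvalue equation with a one-particle weight and use $E_N\le E_{N-1}$. By (2),
$$0=\operatorname{Re}\langle\omega(x_N)^2\Psi,(H_N-E_N)\Psi\rangle\ge\operatorname{Re}\langle\omega(x_N)^2\Psi,(h_\flat)_N\Psi\rangle\ge c\|\omega\Psi\|_{*,N}^2-C_m\|\Psi\|_{*,N}^2 .$$
Since $\|\Psi\|_{*,N}\le C$, letting $L\to\infty$ gives the moment bounds.

For the last claim we may assume $t=t_c$. Then $L_N\le\lambda^{-1}e(t_c)$. By (16) and (18), $\mathcal E(\sqrt{\lambda\rho_\Psi})-e(t_c)\le Cn^{-2/3}$. Lemma 2 gives $|\lambda N-t_c|\le Cn^{-1/3}$. ∎

## 6. Identifying the ground state

Let $R=n^{1/16}$. Put $\theta=1_{\{|x|>R\}}$ if $t>t_1$, and $\theta=0$ otherwise. Lemma 1(c) gives
$$\|f\|^2\le CR\langle f,hf\rangle+\|\theta f\|^2\qquad(f\in H^1\cap\mathfrak h).\tag{20}$$
Write $\mathcal Q=\sum_i(q\theta q)_i$, so that $U\mathcal QU^*=d\Gamma(q\theta q)$.

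**Lemma 7.** Assume $|s|\le Cn^{2/3}$. Let $\Theta\in H^2$ be normalized and symmetric, with
$$\|(H_N-E_N)\Theta\|\le1/n,\qquad\langle\Theta,\mathcal Q\Theta\rangle\le1/n .$$
Then $|z|\le Cn^{-3/32}$, and $\operatorname{dist}(U\Theta,\mathbb C\chi_0)\to0$ uniformly as $n\to\infty$.

*Proof.* **Step 1: localization in $\mathcal N$,** as in [LS, LNSS]. By (16) and (17), $\operatorname{tr}(h\gamma)\le Cn^{1/3}$. Then (20) gives $\langle U\Theta,\mathcal NU\Theta\rangle\le CRn^{1/3}=o(\sqrt n)$.

Let $\xi=\xi_0(\mathcal N/\sqrt n)$, where $0\le\xi_0\le1$ is Lipschitz, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. Let $\chi$ be the normalization of $\xi U\Theta$. Then $\|\chi-U\Theta\|=o(1)$ and $\langle\chi,d\Gamma(q\theta q)\chi\rangle\le2/n$.

For $\hat H=U(H_N-E_N)U^*$ we have
$$\xi\hat H\xi=\tfrac12(\xi^2\hat H+\hat H\xi^2)-\tfrac12[\xi,[\xi,\hat H]].$$
The double commutator involves only blocks of (11) between sectors $\ell,\ell'\le\sqrt n+2$ with $1\le|\ell-\ell'|\le2$. By (12) and $|\sigma|\le Cn^{1/6}$, these blocks have norm $O(\sqrt n)$. Each is multiplied by a factor $O(1/n)$. Hence
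$$\langle\chi,\hat H\chi\rangle\le Cn^{-1/2}.\tag{21}$$

**Step 2: comparison with $\mathbb H$.** On $\mathcal N\le\sqrt n$ we have $(N-\mathcal N)/n=1+O(n^{-1/3})$. On these sectors, (11) and (12) give
$$UH_NU^*\ge L_N+\tfrac12td\sigma^2+\mathbb H+t\sigma\big(a^*(g)+a(g)\big)-Cn^{-1/4}(\mathcal N+1+t\sigma^2).$$
The power $n^{-1/4}$ comes from $\mathbb K_3$. All other errors carry a factor $n^{-1/3}$ or smaller.

Write $Y=Y(\chi)$. By (7) and (20),
$$\langle\chi,(\mathcal N+1)\chi\rangle\le CR(Y+1).\tag{22}$$
Combining these bounds with (6), (10), (16) and (21) gives
$$Y-2t|\sigma|\sqrt{\beta Y}+\tfrac12td\sigma^2\le Cn^{-3/16}(Y+1+t\sigma^2).$$
The left side is at least $(1-\sqrt{2t\beta/d})(Y+\frac12td\sigma^2)$. By (9), $2t\beta/d\le1-c$. Therefore
$$Y+t\sigma^2\le Cn^{-3/16}.$$
This bounds $|z|$, since either $t=t_c$ or $|s|\le S$.

**Step 3.** Apply (20) to $b\chi$ and use $M\ge ch$:
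$$\|b\chi\|^2\le CRY+2\langle\chi,d\Gamma(q\theta q)\chi\rangle+2\|\theta k\|_{HS}^2\langle\chi,(\mathcal N+1)\chi\rangle .$$
We have $RY\le Cn^{-1/8}$ and $\|\theta k\|_{HS}\le C/R$. With (22), the right side tends to zero. Now use (8). ∎

**Proposition 8.** If $N$ is bound, then $|z|\le Cn^{-3/32}$ and, for every $m\ge1$ and $n$ large,
$$|E_N-F_m|\le C_mt|z|^{m+1}.$$

*Proof.* By Lemma 6 and the decay of $u$, for every $p$,
$$\langle\Psi,\mathcal Q\Psi\rangle\le2\int\theta\rho_\Psi+2N\|\theta u\|^2\le C_pn^{-p}.\tag{23}$$
For $t\le t_1$ this is trivial, and $|s|\le S$. So Lemma 7 applies to $\Psi$ in all cases. With Proposition 5 it gives $|\langle\Psi,\Xi_m\rangle|\ge\frac12$. The claim follows from (13) and
$$(E_N-F_m)\langle\Psi,\Xi_m\rangle=\langle\Psi,(H_N-F_m)\Xi_m\rangle.\qquad∎$$

For $|s|\le S$ we rewrite these results. Since $z^\alpha=n^{-|\alpha|/2}s^{\alpha_2}$ and odd orders vanish,
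$$F(s):=F_{2p+1}=L_N+E_B+\lambda\sum_{j=1}^pn^{1-j}Q_j(s).$$
The $Q_j$ are polynomials whose coefficients depend only on $t$ and are uniformly bounded. The first is
$$Q_1(s)=\tfrac12\kappa s^2+\kappa's+\eta_{20}/t,\qquad\kappa'=\tfrac12d+\eta_{11}/t .$$
Propositions 5 and 8 now read
$$E_N\le F(s)+O(\lambda n^{-p})\ \text{ always},\qquad E_N=F(s)+O(\lambda n^{-p})\ \text{ if $N$ is bound}.\tag{24}$$

## 7. Proofs of the theorems

### Proof of Theorem 1

For fixed $N$, regular perturbation theory at $\lambda=0$ gives
$$E_N=-\tfrac14N+\tfrac12\lambda D[u_0^2]N(N-1)+O_N(\lambda^2).\tag{25}$$
For any fixed $N_0$ and large $Z$, this proves binding and the bounds on second differences for all $N\le N_0$. Steps 1 and 2 use $S=2$.

**Step 1: no binding beyond $t_cZ+C$.** Take $t=t_c$, and suppose $N$ is bound with $s\ge0$. The parameters are admissible by (K1). Proposition 8 with $m=2$ gives
$$E_N=L_N+E_B+\tfrac12t_c\kappa\sigma^2+O(\varepsilon|\sigma|+\varepsilon^2+|z|^3),\qquad|z|=o(1).$$
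Comparison with (16) and (9) gives $\sigma^2\le C\varepsilon^2$. That is, $s\le C$.

**Step 2: binding up to $t_cZ-C$.** Suppose $N\ge N_0$ is bound and $t=\lambda(N-1)\le t_c$. Use this base point, so that $N$ and $N+1$ have $s=0$ and $s=1$. By (24) and Lemma 2,
$$E_{N+1}-E_N\le-\mu_t+C\lambda\le-\lambda\big(c(t_cZ-N+1)-C\big).$$
By induction, every $N\le t_cZ-C$ is bound.

So there is $S_0$ such that, with $s=N-1-t_cZ$, every $N\ge1$ with $s\le-S_0$ is bound and no $N$ with $s\ge S_0$ is bound. From now on fix $S\ge S_0+3$.

**Step 3: no gaps.** Suppose $N$ is bound but $N-1$ is not. Let $N'\le N-2$ be the largest bound number below $N$. Then $E_{N'+1}=E_{N'}>E_N$. At $t=t_c$ the corresponding values $s'$ and $s$ lie in $[-S,S]$. By (24) with $p=1$,
$$F(s)-F(s')\le C\lambda^2,\qquad F(s'+1)-F(s')\ge-C\lambda^2 .$$
However,
$$F(s)-F(s')-(s-s')\big(F(s'+1)-F(s')\big)=\tfrac12\lambda\kappa(s-s')(s-s'-1)\ge\lambda\kappa .$$
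This is a contradiction for small $\lambda$. So the bound numbers are exactly $1,\dots,N_c$.

**Step 4: convexity.** Let $N_0\le N<N_c$ and take $t=\min(\lambda(N-1),t_c)$. The numbers $N-1,N,N+1$ are bound and have $|s|\le S$. Since $L_N$ is affine in $N$, (24) gives
$$E_{N+1}-2E_N+E_{N-1}=\lambda\big(\kappa+O(1/N)\big).$$
By (9), this lies between $c\lambda$ and $C\lambda$ once $N_0$ is large enough. Smaller $N$ are covered by (25). For $N\ge N_c$ we have $E_{N+1}=E_N$, so the second difference equals $E_{N-1}-E_N\ge0$. Multiplying by $Z^2$ finishes the proof. ∎

### Proof of Theorem 2

Take $t=t_c$. The function
$$G(\lambda,s)=\frac{F(s-1)-F(s)}\lambda=\sum_{j=1}^p(\lambda/t_c)^{j-1}\big(Q_j(s-1)-Q_j(s)\big)$$
is a polynomial. It satisfies $G(0,s)=\kappa(s_*-s)$, where $s_*=\frac12-\kappa'/\kappa$. Enlarge $S$ so that $|s_*|<S$.

For small $\lambda$ we have $\partial_sG\le-\kappa/2$ on $[-S,S]$. So $G$ has a unique zero $s_p(\lambda)$ there, analytic in $\lambda$. Its Taylor coefficients of order less than $p$ do not change when $p$ is increased. Define $b_j$ by
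$$1+s_p(\lambda)=\sum_{j<p}b_j\lambda^j+O(\lambda^p).$$
In particular $b_0=\frac32-\kappa'/\kappa$.

Let $s_c=N_c-1-t_cZ$. Both $N_c-1$ and $N_c$ are bound, so (24) gives $G(\lambda,s_c)\ge-C\lambda^p$. Since $E_{N_c+1}=E_{N_c}$, it also gives $G(\lambda,s_c+1)\le C\lambda^p$. Hence
$$N_c-C\lambda^p\le t_cZ+1+s_p(\lambda)\le N_c+1+C\lambda^p,\tag{26}$$
which is the assertion. ∎

### Proof of Theorem 3

Fix a large $N$, take $t=t_c$, and let $\lambda$ vary. Then $s=N-1-t_c/\lambda$ increases with $\lambda$. By (K1) and Steps 1 and 2 above, $N$ is bound when $s\le-S_0$ and is not bound when $s\ge S_0$.

We show that in between, $E_{N-1}-E_N$ has negative $\lambda$-derivative wherever it is positive. Since this function is continuous and nonnegative, the binding set is then an interval $0<\lambda<1/Z_c(N)$.

Let $N$ be bound at $\lambda$ with $|s|\le S_0+1$, and let $\Psi$ be the ground state. The eigenvalue is isolated and simple, so $\partial_\lambda E_N=\langle\Psi,V\Psi\rangle$. Take $p=20$ and $\lambda'=\lambda+n^{-10}$. Let $\Xi'$ and $F'$ be the quasimode of order $2p+1$ and its energy at $\lambda'$, for the same $N$ and $t$.

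Hardy's inequality and the kinetic energy bound before (17) give $\|V\Psi\|+\|V\Xi'\|\le Cn^2$. The formula for $F$ gives $|F'-F|\le Cn^{-8}$. So, at coupling $\lambda$,
$$\|(H_N-E_N)\Xi'\|\le Cn^{-8}.$$

Write $\Xi'=\alpha\Psi+\Theta$ with $\Theta\perp\Psi$. As before, $|\alpha|\ge\frac12$. We claim that $\|\Theta\|\le n^{-6}$. Otherwise $\Theta/\|\Theta\|$ satisfies the hypotheses of Lemma 7, by the last display, (13) and (23). Then the orthogonal unit vectors $U\Psi$ and $U\Theta/\|\Theta\|$ are both within $o(1)$ of the line $\mathbb C\chi_0$, which is impossible.

Pairing the quasimode estimate at $\lambda'$ with $\Psi$ gives
$$\alpha(E_N-F')+n^{-10}\big(\alpha\langle\Psi,V\Psi\rangle+\langle V\Psi,\Theta\rangle\big)=O(n^{-20}).$$
Together with (24), this yields
$$\partial_\lambda E_N=n^{10}(F'-F)+O(n^{-4}).$$

For $|s|\le S_0$ the same formula holds for $N-1$, which is bound by Theorem 1. Thus $\partial_\lambda(E_{N-1}-E_N)$ equals, up to $O(n^{-4})$, a difference quotient of $\lambda G(\lambda,N-1-t_c/\lambda)$. The derivative of this function is
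$$\frac{t_c}\lambda\,\partial_sG+O(1)\le-\frac{\kappa t_c}{2\lambda}+O(1).$$
So $\partial_\lambda(E_{N-1}-E_N)<0$, and $Z_c(N)$ exists.

Finally, let $Z\to Z_c(N)$ from both sides in (26). For every $p$ this gives
$$N=t_cZ_c+\sum_{j<p}b_jZ_c^{-j}+O(Z_c^{-p}).$$
Solving for $Z_c$ by repeated substitution gives the stated expansion. ∎
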